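\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\db}{\bar{\mathrm d}}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sx}{\mathsf x}
\newcommand{\sH}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\Re}{\operatorname{Re}}

\title{$(\log t)^{\frac23}$-superdiffusivity to all orders\\ for the 2d stochastic Burgers equation}
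\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the stationary two-dimensional stochastic Burgers equation
\[
\partial_t\eta=\tfrac12\Delta\eta+\fw\cdot\nabla(\eta^2)+\nabla\cdot\xi\,,
\]
with a fixed ultraviolet cut-off and any $\fw\ne0$. Its diffusivity was shown to grow like $(\log t)^{2/3}$, in a Tauberian sense and up to diverging corrections, in [D.~De~Gaspari, L.~Haunschmid-Sibitz, EJP, 2024]. The leading constant, with error $(\log t)^{1/2+o(1)}$, was obtained in [G.~Cannizzaro, Q.~Moulard, F.~Toninelli, 2025]. We prove a complete asymptotic expansion, which contains a single non-universal constant. It begins with
\[
D_\parallel(t)^{3/2}=\frac{3|\fw|^2}{2\pi}\Big[\log t+\Big(\frac13+\log\frac43\Big)\log\log t+\mathrm{const}+o(1)\Big]
\]
for the diffusivity $D_\parallel$ along $\fw$. We also expand the current correlation function, pointwise in time, and so establish the long-time tail $t^{-1}(\log t)^{-1/3}$ predicted by mode-coupling theory. The main step is a proof that the renormalization group flow equation for the diffusivity holds to all orders.
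\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the stochastic Burgers equation
\begin{equation}\label{eq:formal}
\partial_t\eta=\tfrac12\Delta\eta+\fw\cdot\nabla(\eta^2)+\nabla\cdot\xi
\end{equation}
in the critical dimension $d=2$. Here $\xi$ is an $\R^2$-valued space-time white noise, $\fw\in\R^2$ is non-zero, and the initial condition is the invariant spatial white noise. Van Beijeren, Kutner and Spohn \cite{vBKS} proposed \eqref{eq:formal} as a model for driven systems with one conservation law. Their mode-coupling theory gives a current correlation with the non-integrable tail $t^{-1}(\log t)^{-1/3}$. Accordingly, the diffusivity in the direction of $\fw$ should grow like $(\log t)^{2/3}$. The renormalization group analysis of \cite{JS} leads to the same exponent.

The rigorous results concern the diffusivity. Building on the resolvent method of \cite{LQSY}, Yau \cite{Yau} obtained the exponent $2/3$ for the asymmetric simple exclusion process, in the sense of Laplace transforms. The method was later developed for continuum models in \cite{CET,CHST}, and for \eqref{eq:formal} at weak coupling in \cite{CGT}. At fixed coupling, De Gaspari and Haunschmid-Sibitz \cite{DGHS} determined the Laplace transform of the bulk diffusivity of \eqref{eq:formal} up to factors $(\log\log|\log\lambda|)^{\pm(3+\delta)}$. The most precise result so far is due to Cannizzaro, Moulard and Toninelli \cite{CMT}. For a mollified version of \eqref{eq:formal} they prove a Gaussian scaling limit, and show that the longitudinal diffusivity equals
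\begin{equation}\label{eq:CMT}
\Big(\frac{3|\fw|^2}{2\pi}\Big)^{2/3}(\log t)^{2/3}+O\big((\log t)^{1/2+o(1)}\big)\,.
\end{equation}
The scaling limit was extended to general nonlinearities in \cite{CKM}. Moulard \cite{Mou} recently treated the exclusion process, with the same error term as in \eqref{eq:CMT}. For the related problem of diffusion in a critically correlated incompressible drift, see \cite{CMOW,ABK}.

We determine the diffusivity up to an error $O((\log t)^{-J})$, for every $J$. In particular, the error in \eqref{eq:CMT} turns out to vanish as $t\to\infty$: it is asymptotic to an explicit multiple of $(\log t)^{-1/3}\log\log t$. We obtain the same precision for the current correlation itself. To our knowledge, not even the order of magnitude of its tail had been proved.

The paper is organized as follows. Subsection~\ref{se:result} contains the definitions and the main theorem. Section~\ref{se:prelim} introduces the generator on Fock space. In Section~\ref{se:trunc} we pass to infinite volume and show that very few chaoses matter. Section~\ref{se:iter} derives the flow equation, from which the main theorem is deduced in Section~\ref{se:main}. Appendix~\ref{ap:repl} proves a replacement lemma needed in Section~\ref{se:iter}, and Appendix~\ref{ap:twoloop} evaluates the second coefficient of the flow.

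\subsection{Regularization and Green--Kubo formula}\label{se:result}

We use the setting of \cite{DGHS}. Let $\mathbb T_N^2$ be the torus of side $2\pi N$, and let $\Pi$ remove the Fourier modes with $|k|>1$. Let $\eta$ be the stationary solution on $\mathbb T_N^2$ of
\begin{equation}\label{eq:SBE}
\partial_t\eta=\tfrac12\Delta\eta+\fw\cdot\Pi\nabla(\Pi\eta)^2+\nabla\cdot\xi\,,
\end{equation}
started from mean-zero white noise. The current correlation, the bulk diffusivity and its Laplace transform are
\begin{gather*}
\sC^N(t)=\int_{\mathbb T^2_N}\mathbf E\Big[\Pi{:}(\Pi\eta)^2{:}(t,\sx)\;\Pi{:}(\Pi\eta)^2{:}(0,0)\Big]\dd\sx\,,\\
D^N(t)=1+\frac{|\fw|^2}{t}\int_0^t\!\int_0^s\sC^N(r)\,\dd r\,\dd s\,,\qquad
\cD^N(\lambda)=\int_0^\infty e^{-\lambda t}\,tD^N(t)\,\dd t\,,
\end{gather*}
where ${:}X^2{:}=X^2-\mathbf E X^2$. The quantity $D^N$ is the average of the longitudinal diffusivity and the transversal one, which equals $1$. Thus it is $D_\parallel=2D^N-1$ that should be compared with \eqref{eq:CMT}. By Proposition~\ref{pr:limit} below, the three functions converge as $N\to\infty$. We denote the limits by $\sC$, $D$ and $\cD$.

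\begin{theorem}\label{th:main}
Let $\kappa=\frac13+\log\frac43$. There are polynomials $p_1,p_2,\dots$, with $p_1(u)=\kappa^2u+\mathrm{const}$, such that the following holds. For every $\fw\neq0$ there is $\gamma=\gamma(|\fw|)\in\R$ for which the formal series
\begin{equation}\label{eq:Phi}
\Phi(\ell)=\Big(\frac{3|\fw|^2}{2\pi}\Big)^{2/3}\Big(s+\kappa\log s+\sum_{j\ge1}\frac{p_j(\log s)}{s^j}\Big)^{2/3},\qquad s=\ell+\gamma\,,
\end{equation}
gives the asymptotic expansions
\begin{align}
2\lambda^2\cD(\lambda)-1&\simeq\Phi(|\log\lambda|)\,,&&\lambda\downarrow0\,,\label{eq:main1}\\
2D(t)-1&\simeq\Big(\frac1{\Gamma(2+\partial)}\Phi\Big)(\log t)\,,&&t\uparrow\infty\,,\label{eq:main2}\\
2|\fw|^2\,t\,\sC(t)&\simeq\Big(\frac{\partial}{\Gamma(1+\partial)}\Phi\Big)(\log t)\,,&&t\uparrow\infty\,.\label{eq:main3}
\end{align}
Here $\partial=\dd/\dd\ell$, and functions of $\partial$ stand for their Taylor series at $0$. The symbol $\simeq$ means that, for every $J$, truncating the series after sufficiently many terms leaves an error $O(\ell^{-J})$, with $\ell=|\log\lambda|$ or $\ell=\log t$.
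\end{theorem}

Writing $\gamma_E$ for Euler's constant, the first terms of \eqref{eq:main2} and \eqref{eq:main3} are
\begin{gather}
(2D(t)-1)^{3/2}=\frac{3|\fw|^2}{2\pi}\Big[\log t+\kappa\log\log t+\gamma+\gamma_E-1+\frac{\kappa^2\log\log t+O(1)}{\log t}\Big]\,,\\
\sC(t)=\frac{1+O(\log\log t/\log t)}{(12\pi^2|\fw|^2)^{1/3}\;t\,(\log t)^{1/3}}\,.\label{eq:tail}
\end{gather}
The error term in \eqref{eq:tail} is integrable at infinity and the main term is monotone. Hence the noise spectrum $\int_0^\infty\cos(\omega t)\sC(t)\dd t$ equals $\int_0^{1/\omega}\sC(t)\dd t+O(1)$, and is asymptotic to a multiple of $|\log\omega|^{2/3}$ as $\omega\downarrow0$. This is the excess noise of \cite{vBKS}. We do not compute $\gamma$, and we do not claim that the series \eqref{eq:Phi} converges.

\begin{remark}
The resolvent analysis is carried out both for the sharp cut-off $\Pi$ and for smooth cut-offs, such as the mollifiers of \cite{CMT}. The polynomials $p_j$ are the same in all cases, so the cut-off enters only through $\gamma$. The one step that we write only for \eqref{eq:SBE} is Proposition~\ref{pr:limit}, which identifies the correlation of the SPDE with a resolvent on Fock space.
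\end{remark}

\subsection{Sketch of the main proof}

As in \cite{LQSY,Yau,DGHS}, the function $\nu(\lambda)=2\lambda^2\cD(\lambda)-1$ is a matrix element of the resolvent. It is given by a continued fraction in operators $H_n$, where $H_n$ acts on the $n$-th chaos. Those works bound $H_n$ alternately from above and from below. We compare $H_n$ instead with the unknown function $\nu$ itself, using two facts.

The first is that the resolvent does not couple widely separated scales (Lemma~\ref{le:local}). The second is that, on momenta far below $\sqrt\lambda$, every $H_n(\lambda)$ acts as a viscosity of size $\nu(\lambda)-1$ in the direction of $\fw$ (Lemma~\ref{le:decouple}). Both hold up to errors smaller than any power of $\ell^{-1}$, where $\ell=|\log\lambda|$. The separation of scales that they require is only a power of $\log\ell$ on the logarithmic scale. This is possible because only a power of $\log\ell$ chaoses matter (Proposition~\ref{pr:trunc}).

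What is left is a closed system of equations on a narrow window of scales, with the small parameter $g=|\fw|^2/(\pi\nu^{3/2})$. Iterating it gives the flow equation $\dd\nu/\dd\ell\simeq\nu(g+b_2g^2+\cdots)$. The argument also works for complex Laplace variables very close to the imaginary axis. We can therefore invert the Laplace transform without a Tauberian theorem.

The form of the flow equation is the one expected from the renormalization group \cite{JS}. Its first term appears rigorously in \cite{CMT}, and we also borrow from there the idea of dividing the generator into a high-momentum part $\sharp$ and a remainder $\flat$. The iteration in Lemma~\ref{le:local} is Widman's hole-filling \cite{Wid}. We are not aware of an earlier computation of $\kappa$, but claim no priority for its formal derivation.

\section{Preliminaries}\label{se:prelim}

\subsection{Notation}

We set $\alpha=|\fw|$, $\iota=\sqrt{-1}$ and $\db q=\dd q/(2\pi)^2$. The components of $k\in\R^2$ along and across $\fw$ are $k^\parallel$ and $k^\perp$. We write $k_{1:m}=(k_1,\dots,k_m)$, and $\Sym$ is the average over permutations of the variables.

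The cut-off $\chi$ is either the indicator of the unit disc, or a real even Schwartz function with $|\chi|\le\chi(0)=1$. We put $\mathbb J(q,q')=\chi(q)\chi(q')\chi(q+q')$. The constants $c,C$ and those in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\alpha$, on $\chi$ and on parameters declared to be fixed. They are uniform in everything else.

\subsection{Chaos Decomposition}

For $p\in\R^2$ and $m\geq2$, let $\sH_m^p$ be the space of symmetric functions on $\{k_1+\dots+k_m=p\}$ with scalar product
\[
\langle\psi,\varphi\rangle=m!\int\overline\psi\,\varphi\;\db k_1\cdots\db k_{m-1}\,.
\]
This is the part of the $m$-th Wiener chaos with total momentum $p$. We call it \emph{level} $m$, and we call the $k_i$ \emph{particles}. On $\bigoplus_m\sH^p_m$, we write $u_m=\pi_mu$ for the components of $u$ and $\cN$ for the number operator. We use the multiplication operators
\[
S^\parallel=\tfrac12\sum_i(k_i^\parallel)^2\,,\qquad S^\perp=\tfrac12\sum_i(k_i^\perp)^2\,,\qquad S=S^\parallel+S^\perp\,.
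\]
For $W\ge0$ let $\|u\|_W=\|W^{1/2}u\|$, and abbreviate $\|u\|_\parallel=\|u\|_{S^\parallel}$. Given a Laplace variable $z$, we always write $x=\Re z>0$ and
\[
\|u\|_\pm=\|(x+S)^{\pm1/2}u\|\,.
\]
Finally, $\fn_p\in\sH_2^p$ is the function $\chi(k_1)\chi(k_2)$, and $\fn=\fn_0$. Note that $\|\fn_p\|_-^2\lesssim\log(2+1/x)$.

\subsection{The Generator}

The generator is $\cL=-S+B-B^*$, where, for $\varphi$ in level $m$ and $\psi$ in level $m+1$,
\begin{equation}\label{eq:B}
\begin{aligned}
B\varphi&=m\alpha\Sym\big[\mathbb J(k_1,k_2)\,(k_1+k_2)^\parallel\,\varphi(k_1+k_2,k_{3:m+1})\big]\,,\\
B^*\psi&=m(m+1)\alpha\Sym\Big[k_1^\parallel\int\mathbb J(q,k_1-q)\,\psi(q,k_1-q,k_{2:m})\,\db q\Big]\,.
\end{aligned}
\end{equation}
Its relation to \eqref{eq:SBE} is recalled in the proof of Proposition~\ref{pr:limit}.

A \emph{splitting} turns a configuration $k=k_{1:m}$ into $k'=(q,k_1-q,k_{2:m})$. We call $q$ and $k_1-q$ the \emph{children}. One always has $S(k')\ge S(k)/2$. Let $\Omega$ be a set of splittings that is invariant under exchanging the children and under permuting $k_{2:m}$. We define $B^\Omega$ by inserting $\mathbf 1_\Omega$ in the first line of \eqref{eq:B}, and we let $\Omega_k$ be the set of $q$ allowed for a given $k$.

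\begin{lemma}\label{le:basic}
Let $E>0$ and $\mu\ge1$ be numbers and $W=E+S^\perp+\mu S^\parallel$. Suppose that the area of $\Omega_k$ is at most $\varrho\inf_{q\in\Omega_k}W(k')$, for every $k$. Then, for $\varphi$ in level $m$,
\begin{align}
\|W^{-1/2}B^\Omega\varphi\|^2&\lesssim m\,\mu^{-1/2}\log(1+m\sqrt\mu\,\varrho)\,\|\varphi\|_\parallel^2\,,\label{eq:basic1}\\
\|B\varphi\|_-^2&\lesssim m\log(2+m/x)\,\|\varphi\|_\parallel^2\,.\label{eq:basic2}
\end{align}
The bound \eqref{eq:basic1} uses only $|\mathbb J|\le1$.
\end{lemma}

\begin{proof}
Write $B^\Omega\varphi=\frac{2\alpha}{m+1}\sum_{i<j}t_{ij}$, where $t_{ij}$ is the term in which $k_i,k_j$ are the children. Let $e(q)=\frac12((q^\perp)^2+\mu(q^\parallel)^2)$ and $W_{ij}=W/m+e(k_i)+e(k_j)$. Since $\sum_{i<j}W_{ij}\le2mW$, the Cauchy--Schwarz inequality gives $W^{-1}|\sum t_{ij}|^2\le2m\sum|t_{ij}|^2/W_{ij}$. By symmetry,
\[
\|W^{-1/2}B^\Omega\varphi\|^2\le8\alpha^2m\,\|\varphi\|_\parallel^2\,\sup_k\int_{\Omega_k}\frac{\chi(q)^2\,\db q}{W(k')/m+e(q)}\,.
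\]
Replace $W(k')$ by its infimum and $\chi^2$ by $1$. Among sets of given area, the integral is then largest for an ellipse $\{e\le\mathrm{const}\}$. This gives \eqref{eq:basic1}. For \eqref{eq:basic2}, take $\mu=1$ and $E=x$, and use $W\ge x$ and the decay of $\chi$.
\end{proof}

Let $\cL_n$ be the compression of $\cL$ to the levels $m\ge n$.

\begin{lemma}\label{le:resolvent}
Let $\Re z>0$, $n\geq2$ and $\|f\|_-<\infty$. There is a unique $u=R_n(z)f$ with $\|u\|_+<\infty$ that solves $(z-\cL_n)u=f$ level by level. It satisfies
\begin{equation}\label{eq:energy}
\|u\|_+^2=\Re\langle u,f\rangle\le\|f\|_-^2\,,
\end{equation}
and it is the limit in $\|\cdot\|_+$ of the solutions of the equations compressed to finitely many levels.
\end{lemma}

\begin{proof}
Let $T$ be the compression of $(x+S)^{-1/2}(B-B^*)(x+S)^{-1/2}$ to the levels $m\ge n$. It is skew-symmetric and block tridiagonal. By \eqref{eq:basic2}, the norms of its blocks are bounded by numbers $a_m$ with $\sum1/a_m=\infty$. If $v$ is square summable and $(1\pm T)v=0$, then $\sum_{j\le m}\|v_j\|^2\le a_m\|v_m\|\|v_{m+1}\|$. Dividing by $a_m$ and summing shows that $v=0$. So $T$ is essentially skew-adjoint on vectors with finitely many levels (Carleman's criterion). Adding the bounded skew-adjoint operator $(z-x)(x+S)^{-1}$ preserves this property, and all the claims follow.
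\end{proof}

On level $n$ define
\[
H_n(z)=B^*\pi_{n+1}R_{n+1}(z)B\,,\qquad M_n(z)=z+S+H_n(z)\,.
\]
Eliminating the higher levels gives, for $f$ in level $n$,
\begin{equation}\label{eq:schur}
R_n(z)f=v+R_{n+1}(z)Bv\,,\qquad v=M_n(z)^{-1}f\,.
\end{equation}
The operator $B$ commutes with complex conjugation, and $R_n(z)^*=(-1)^{\cN}R_n(\bar z)(-1)^{\cN}$. In particular $M_n(z)^*=M_n(\bar z)$. Our main objects are the analytic functions
\begin{equation}\label{eq:nu}
\sigma_p(z)=2\alpha^2\langle\fn_p,R_2(z)\fn_p\rangle\,,\qquad\nu(z)=1+\sigma_0(z)\,.
\end{equation}
For small real $\lambda$ and $\ell=|\log\lambda|$, \eqref{eq:basic2} and \eqref{eq:energy} give $0\le H_2(\lambda)\le C\ell S^\parallel$. Hence
\begin{equation}\label{eq:apriori}
\sqrt\ell\lesssim\langle\fn,(\lambda+S+C\ell S^\parallel)^{-1}\fn\rangle\lesssim\nu(\lambda)\lesssim\ell\,.
\end{equation}
This is the only a priori information on $\nu$ that we need.

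\section{Truncated Resolvent Equation}\label{se:trunc}

We first connect \eqref{eq:nu} with the Burgers equation.

\begin{proposition}\label{pr:limit}
Let $\chi$ be the indicator of the unit disc. As $N\to\infty$, the functions $\sC^N$ converge locally uniformly to a bounded continuous function $\sC$, and
\[
\nu(z)=1+2\alpha^2\int_0^\infty e^{-zt}\sC(t)\,\dd t\,,\qquad\Re z>0\,.
\]
Consequently $D^N$ and $\cD^N$ converge, and $2\lambda^2\cD(\lambda)-1=\nu(\lambda)$.
\end{proposition}

\begin{proof}
On the torus, momenta lie in $N^{-1}\mathbb Z^2\setminus\{0\}$, and $\int\db q$ is replaced by $(2\pi N)^{-2}\sum_q$. Translation invariant observables have total momentum zero, and their squared norm is then the variance per unit area. By \cite[Lemma 2.4]{DGHS}, which is taken from \cite{CGT}, the generator of \eqref{eq:SBE} acts on them as $-S-\iota B-\iota B^*$. Conjugation by $\iota^{\cN}$ turns this into the discrete version $\cL^N$ of $\cL$. Therefore $\sC^N(t)=\langle\fn,e^{t\cL^N}\fn\rangle$.

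For $\lambda>0$ let $I^N=\langle\fn,(\lambda-\cL^N)^{-1}\fn\rangle$, and let $I^N_m$ be the same quantity with $\cL^N$ compressed to the levels $\le m$. By \cite[Lemma 2.1]{LQSY}, in the form of \cite[Lemma 3.2]{DGHS}, one has $I^N_{2j+1}\le I^N\le I^N_{2j}$ for all $j\geq1$.

Fix $m$. Then $I^N_m=\langle\phi,(1-T)^{-1}\phi\rangle$, where $\phi=(\lambda+S)^{-1/2}\fn$ and $T$ is the discrete truncated version of the operator in Lemma~\ref{le:resolvent}. This operator is skew-adjoint and bounded uniformly in $N$. By \eqref{eq:B}, each moment $\langle\phi,T^j\phi\rangle$ is a finite sum of Riemann sums of bounded, compactly supported functions. The arguments of the cut-offs are non-zero linear forms in the summation variables, so these functions are continuous almost everywhere. Thus the moments converge to their continuum analogues. So do the spectral measures, and hence so does $I^N_m$. Letting $m\to\infty$ and using Lemma~\ref{le:resolvent}, we get $I^N\to\langle\fn,R_2(\lambda)\fn\rangle$.

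Finally, $|\sC^N|\le\|\fn\|^2\lesssim1$ and $|\partial_t\sC^N|\le\|\fn\|\|\cL^N\fn\|\lesssim1$. The Arzel\`a--Ascoli theorem and the uniqueness of Laplace transforms finish the proof.
\end{proof}

From now on $A\ge1$ is fixed, $\ell$ is a large parameter, and
\[
K=\lceil(\log\ell)^{12}\rceil\,.
\]
We call $z$ \emph{admissible} if $e^{-2\ell}\le|z|\le e^{-\ell/2}$ and $|z|\le\ell^A\Re z$. A quantity is \emph{negligible} if it is $O(\ell^{-J})$ for every fixed $J$. The letter $\eps$ denotes negligible quantities, which may change from line to line. For admissible $z$ and vectors in the levels $\le2K$, \eqref{eq:basic2} gives
\begin{equation}\label{eq:crude}
\|B\varphi\|_-\lesssim\sqrt{K\ell}\,\|\varphi\|_\parallel\,,\qquad\|(z-\cL_n)\varphi\|_-\lesssim\ell^{A+1}\|\varphi\|_+\,.
\end{equation}

\begin{proposition}[Truncation in chaos]\label{pr:trunc}
Fix $n\ge2$. Let $z$ be admissible, $p\in\R^2$, $f\in\sH^p_n$, $u=R_n(z)f$ and $u'=\sum_{m\le K}u_m$. Then
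\[
\|u-u'\|_++\|(z-\cL_n)u'-f\|_-\le\eps\|f\|_-\,.
\]
\end{proposition}

\begin{proof}
Let $d_m=\|u_m\|_+^2$ and $T_m=\sum_{j\ge m}d_j$. Since $(z-\cL_n)u'-f=-Bu_K-B^*u_{K+1}$, it suffices to prove $T_K\le\eps T_n$. All the levels considered below are at most $2K$. Set $\Theta=K^{2/3}\log\ell$, and introduce the multiplication operators
\[
L=\log_+\frac1{|z|+S}\,,\qquad\mu=(K+L)^{2/3}\,,\qquad W=x+S^\perp+\mu S^\parallel\,.
\]
Note that $K^{2/3}\le\mu\lesssim\ell^{2/3}$.

\medskip\noindent\textbf{Step 1.} Call a splitting \emph{sharp} if both children have squared length at least $\ell(|z|+S(k))$, and \emph{flat} otherwise. This gives $B=B^\sharp+B^\flat$. For flat splittings, \eqref{eq:basic1} applies with $\varrho\lesssim\ell^{A+1}$. Using it with the constants $1$ and $K^{2/3}$ in the role of $\mu$, we get
\begin{equation}\label{eq:flat}
\|B^\flat\varphi\|_-^2\lesssim K\log\ell\,\|\varphi\|_\parallel^2\,,\qquad\|W^{-1/2}B^\flat\varphi\|^2\lesssim\Theta\|\varphi\|_\parallel^2\,.
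\end{equation}
After a sharp splitting, the children are the two largest particles. The terms $t_{ij}$ from the proof of Lemma~\ref{le:basic} therefore have disjoint supports. So for $\varphi$ in level $m$ and any symmetric function $V\ge0$,
\begin{equation}\label{eq:diag}
\|B^\sharp\varphi\|_V^2=2\alpha^2m\,m!\int|k_1^\parallel\varphi(k)|^2\Big(\int_{\mathrm{sharp}}\mathbb J(q,k_1-q)^2\,V(k')\,\db q\Big)\db k_{1:m-1}\,.
\end{equation}
In the inner integral $|z|+S(k')\asymp|q|^2$, and so $\mu(k')\asymp\mu_q:=(K+\log_+|q|^{-2})^{2/3}$. Take $V=W^{-1}$. The angular integral gives $O(\mu_q^{-1/2}|q|^{-2})$, and $\int_0^L(K+s)^{-1/3}\dd s\le\frac32\mu$. Hence
\begin{equation}\label{eq:sharp}
\|W^{-1/2}B^\sharp\varphi\|^2\lesssim\|\varphi\|_{\mu S^\parallel}^2\,.
\end{equation}

\medskip\noindent\textbf{Step 2.} Let $\tau\in(0,1)$ be a small constant to be chosen. In this step the implicit constants do not depend on $\tau$, provided that $\ell$ is large. For $m>n$ define the test function
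\[
\psi=\mathbf 1_{\{\mu S^\parallel\le\tau^2W\}}\,W^{-1}B^\sharp u_{m-1}\,.
\]
Then $\langle\psi,B^\sharp u_{m-1}\rangle=\|\psi\|_W^2$ and $\|\psi\|_{\mu S^\parallel}\le\tau\|\psi\|_W$.

To bound $\|\psi\|_W$ from below, restrict the inner integral in \eqref{eq:diag} to
\[
4\ell(|z|+S(k))\le|q|^2\le c\,,\qquad|q^\parallel|\le c\,\tau\mu_q^{-1/2}|q|\,.
\]
These splittings are sharp and have $\mathbb J\ge\frac12$. Because $\mu/\ell\to0$, they also satisfy $W(k')\asymp|q|^2$ and $\mu S^\parallel\le\tau^2W$ at $k'$. Their contribution is at least $c\tau\int_C^{L-\log4\ell}(K+s)^{-1/3}\dd s$, where $L=L(k)$. This is $\gtrsim\tau\mu(k)$ if $L\ge K$. If $L<K$, then $\mu(k)\le2K^{2/3}$. Writing $X_m=\|u_m\|_W^2$, we conclude that
\begin{equation}\label{eq:obs}
\tau X_{m-1}\lesssim\|\psi\|_W^2+K^{2/3}d_{m-1}\,.
\end{equation}
Testing the equation $Bu_{m-1}=(z+S)u_m+B^*u_{m+1}$ against $\psi$ gives
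\[
\|\psi\|_W^2=\langle\psi,(z+S)u_m\rangle+\langle B^\sharp\psi,u_{m+1}\rangle+\langle B^\flat\psi,u_{m+1}\rangle-\langle\psi,B^\flat u_{m-1}\rangle\,.
\]
On the support of $\psi$ we have $|z|\le S$, and $\|\psi\|_\parallel^2\le K^{-2/3}\|\psi\|_W^2$. By \eqref{eq:flat} and \eqref{eq:sharp}, the four terms are at most $C\|\psi\|_W$ times the square roots of $d_m$, $\tau^2X_{m+1}$, $\Theta d_{m+1}$ and $\Theta d_{m-1}$, respectively. Insert this in \eqref{eq:obs}, divide by $\tau$, and fix $\tau$ small. With a constant that now depends on $\tau$, we obtain
\begin{equation}\label{eq:contract}
X_{m-1}\le e^{-1}X_{m+1}+C\Theta(d_{m-1}+d_m+d_{m+1})\,.
\end{equation}

\medskip\noindent\textbf{Step 3.} Let $r=\lceil\log\ell\rceil$. Iterating \eqref{eq:contract} $r$ times and using $X_j\lesssim\ell^{2/3}d_j$ gives $X_m\lesssim\Theta\sum_{j=m}^{m+2r}d_j$ for $n\le m\le K+1$. The part of $u$ above level $m$ equals $R_{m+1}(z)Bu_m$. So \eqref{eq:energy}, \eqref{eq:flat} and \eqref{eq:sharp} yield
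\begin{align*}
T_{m+2r+2}\le T_{m+1}=\Re\langle u_{m+1},Bu_m\rangle&\lesssim\sqrt{X_mX_{m+1}}+\sqrt{K\log\ell}\,\sqrt{d_md_{m+1}}\\
&\lesssim\Theta\,(T_m-T_{m+2r+2})\,.
\end{align*}
Thus $T_{m+2r+2}\le(1-c/\Theta)T_m$ for $n\le m\le K$. It follows that $T_K\le e^{-cK/(r\Theta)}T_n\le e^{-c(\log\ell)^2}T_n$.
\end{proof}

\section{Iterative Estimates}\label{se:iter}

This section proves the flow equation. For $\lambda>0$ define the running coupling constant
\[
g=g(\lambda)=\frac{\alpha^2}{\pi\,\nu(\lambda)^{3/2}}\,.
\]

\begin{theorem}[Flow equation]\label{th:flow}
There are functions $b_1,b_2,\dots$ on $(-\frac\pi2,\frac\pi2)$, independent of $\alpha$ and $\chi$, with
\[
b_1(0)=1\,,\qquad b_2(0)=\tfrac12\big(1+3\log\tfrac43\big)\,,
\]
such that the following holds. Fix $A$ and $J$, and let $\lambda=e^{-\ell}$. As $\ell\to\infty$ one has $g\sim2/(3\ell)$ and, uniformly over $z=\lambda e^{\iota\vartheta}$ with $\cos\vartheta\ge\ell^{-A}$,
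\begin{equation}\label{eq:flow}
-z\,\nu'(z)=\nu(\lambda)\sum_{i=1}^Jb_i(\vartheta)\,g^i+O(\ell^{-J})\,.
\end{equation}
\end{theorem}

The proof rests on two lemmas. The first says that a high-energy source produces a high-energy solution, which is insensitive to the Laplace variable.

\begin{lemma}[Locality in scale]\label{le:local}
Fix $n\ge2$. Let $z$ be admissible and $E\ge|z|$, and let $f\in\sH^0_n$ be supported on $\{S\ge Ee^{2K^4}\}$. There is $\tilde u$, supported on $\{S\ge Ee^K\}$, such that
\[
\|R_n(\zeta)f-\tilde u\|_+\le\eps\|f\|_-\qquad\text{whenever }|\zeta|\le E\text{ and }\Re\zeta\ge x\,.
\]
\end{lemma}

\begin{proof}
Assume $\|f\|_-=1$. Let $u'$ be as in Proposition~\ref{pr:trunc}, so that $(z-\cL_n)u'=f+r$ with $\|r\|_-\le\eps$. For a configuration with $m\ge n$ particles, set
\[
\Lambda(k)=\min_{I_1,\dots,I_n}\ \max_{j}\Big|\sum_{i\in I_j}k_i\Big|^2\,,
\]
where the minimum is over partitions of $\{1,\dots,m\}$ into $n$ non-empty blocks. Then $\Lambda\le2mS$, and $\Lambda\ge2S/n$ on level $n$. Let $Q_t=\mathbf 1_{\{\Lambda\le t\}}$ and $Q_t^c=1-Q_t$. A splitting cannot increase $\Lambda$, so $Q_t^cBQ_t=0$ and $Q_tB^*Q_t^c=0$.

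Consider a splitting with $m\le K$ and $\Lambda(k')\le t\le t'<\Lambda(k)$. An optimal partition of $k'$ must separate the children, since otherwise it would induce a partition of $k$. Hence $|q+\sum_{i\in I}k_i|^2\le t$ for some $I\subset\{2,\dots,m\}$. This confines $q$ to a set of area at most $2^K\pi t$. Moreover $S(k')\ge t'/(4K)$. By \eqref{eq:basic1}, on the levels $\le K$,
\[
\|Q_tBQ_{t'}^c\varphi\|_-^2\lesssim K\log\big(1+CK^22^K\,t/t'\big)\,\|\varphi\|_+^2\,.
\]
The prefactor is $O(K^2)$ for $t'=t$, and it is negligible for $t'=e^Kt$.

Now let $t_i=Ee^{(i+2)K}$ and $h_i=\|Q_{t_i}u'\|_+^2$, for $0\le i\le K^3$. We have $Q_{t_i}f=0$. Testing the equation against $Q_{t_i}u'$ gives
\[
h_i=\Re\big\langle Q_{t_i}u',\;r+B(Q_{t_{i+1}}-Q_{t_i})u'+BQ^c_{t_{i+1}}u'\big\rangle\,.
\]
Therefore $h_i\le CK^2(h_{i+1}-h_i)+\eps$, which implies $h_i\le(1-cK^{-2})h_{i+1}+\eps$. Since $h_{K^3}\le1$, we find $h_0\le e^{-cK}+K^3\eps$, and this is negligible.

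Set $\tilde u=Q_{t_0}^cu'$. It is supported on $\{S\ge t_0/(2K)\}\subset\{S\ge Ee^K\}$. By \eqref{eq:crude}, $\|(z-\cL_n)\tilde u-f\|_-\le\eps$. Also $|\zeta-z|\,\|\tilde u\|_-\le2e^{-K}\|\tilde u\|_+$, so the same bound holds with $\zeta$ in place of $z$. The claim follows from \eqref{eq:energy} at $\zeta$, because $\Re\zeta\ge x$.
\end{proof}

The second lemma says that slow particles are dressed independently of one another, and that each of them feels exactly the viscosity $\nu$.

\begin{lemma}[Decoupling]\label{le:decouple}
Fix $n\ge2$. Let $y$ be real and admissible, and let $\varphi\in\sH_n^0$ be supported on $\{S\le E\}$, where $E=\frac12ye^{-K^2}$. Then, for every $\psi\in\sH_n^0$ with $\|\psi\|_+<\infty$,
\[
\big|\big\langle\psi,\big(H_n(y)-(\nu(y)-1)S^\parallel\big)\varphi\big\rangle\big|\le\eps\,\|\psi\|_\parallel\|\varphi\|_\parallel\,.
\]
\end{lemma}

\begin{proof}
In this proof the norms $\|\cdot\|_\pm$ are taken with $x=y$, and we assume $\|\varphi\|_\parallel=1$. Let $\phi_p$ be the part of $R_2(y)\fn_p$ in the levels $\le K$. By \eqref{eq:energy} and Proposition~\ref{pr:trunc}, uniformly in $p$,
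\[
\|\phi_p\|^2\lesssim\ell/y\,,\qquad(y-\cL_2)\phi_p=\fn_p+r_p\,,\qquad\|r_p\|_-\le\eps\,.
\]
We replace one particle of $\varphi$ by the cluster $\phi_p$. That is, we set
\[
\Xi[\phi]=n\alpha\sum_{j}\Sym\Psi_j\,,\qquad
\Psi_j(q_{1:j},k_{2:n})=(\pi_j\phi_p)(q_{1:j})\;\chi(p)\,p^\parallel\,\varphi(p,k_{2:n})\,,
\]
where $p=q_1+\dots+q_j$. We call $k_{2:n}$ the \emph{spectators}. Note that $\Xi[\fn]=B\varphi$, and that the plain $L^2$ norms satisfy $\sum_jj!\,\|\Psi_j\|_{L^2}^2\lesssim\ell/y$. Symmetrization is a contraction in $L^2$, and $(j+n)!\le(K+n+1)^nj!$ for $j\le K+1$. Hence all the combinatorial factors below are at most $K^C$.

Apply $y+S-B+B^*$ to $\Xi[\phi]$, and sort the terms according to the particles on which the operators act. Consider first the terms that involve only the cluster. In the levels above $n$ they sum to $B\varphi+\Xi[r]$, and $\|\Xi[r]\|_-\le\eps$. In level $n$ there is one such term, which comes from merging the two particles of $\pi_2\phi_p$. By \eqref{eq:B} and \eqref{eq:nu} it equals
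\begin{equation}\label{eq:self}
\sum_{i=1}^n\tfrac12(k_i^\parallel)^2\,\chi(k_i)^2\,\sigma_{k_i}(y)\,\varphi(k_{1:n})\,.
\end{equation}
Every other term involves a spectator $k$, and $|k|^2\le2E$. There are three types.
\begin{itemize}
\item[(a)] $S$ acts on the spectators. This multiplies $\Psi_j$ by at most $E$. The norm $\|\cdot\|_-$ of these terms is thus $\lesssim K^CE\,y^{-1/2}(\ell/y)^{1/2}$.
\item[(b)] $B$ splits $k$. This gives a factor $|k^\parallel|\le\sqrt{2E}$, and the new momentum contributes $\int\chi(q)^2(y+|q|^2/2)^{-1}\db q\lesssim\ell$. The norm $\|\cdot\|_-$ is $\lesssim K^C(E\ell)^{1/2}(\ell/y)^{1/2}$.
\item[(c)] $B^*$ merges $k$ with another particle, giving a particle $\tilde k$. The result is $\tilde k^\parallel$ times an integral of $\mathbb J\Psi_j$ over $k$, which ranges in a disc of area $2\pi E$. By Cauchy--Schwarz this integral has $L^2$ norm $\lesssim\sqrt E\,\|\Psi_j\|_{L^2}$. The pairing of these terms with any vector $h$ is therefore $\lesssim K^CE^{1/2}(\ell/y)^{1/2}\|h\|_\parallel$.
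\end{itemize}
All three bounds are negligible, since $E/y\le e^{-K^2}$. By \eqref{eq:energy}, $\|R_{n+1}(y)B\varphi-\Xi[\phi]\|_+\le\eps$. Together with \eqref{eq:basic2} this gives
\[
\langle\psi,H_n(y)\varphi\rangle=\langle\psi,B^*\pi_{n+1}\Xi[\phi]\rangle+O(\eps\|\psi\|_\parallel)\,.
\]
The vector $B^*\pi_{n+1}\Xi[\phi]$ consists of \eqref{eq:self} and terms of type (c). On the support of $\varphi$ we have $\chi(k_i)=1+O(\eps)$, and $\sigma_{k_i}(y)=\nu(y)-1+O(\eps)$ by Lemma~\ref{le:boost}. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flow}]
Write $\nu=\nu(\lambda)$. By \eqref{eq:apriori}, $\ell^{-3/2}\lesssim g\lesssim\ell^{-3/4}$. Choose any window width
\begin{equation}\label{eq:w}
(\log\ell)^{50}\le w\le(\log\ell)^{52}\,,
\end{equation}
and define, in total momentum zero,
\[
G=S^\perp+\nu S^\parallel\,,\quad E_j=\lambda e^{jw}\,,\quad P_j=\mathbf 1_{\{G\le E_j\}}\,,\quad\|f\|_{\pm*}=\|(\lambda+G)^{\pm1/2}f\|\,.
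\]
The indices $j\geq0$ and $n\geq2$ are fixed below, and $\zeta$ ranges over $\{z,E_0,\dots,E_j\}$. The norms $\|\cdot\|_{\pm*}$ and $\|\cdot\|_\pm$ agree up to powers of $\ell$, so they give the same notion of negligible. Operators such as $M_n$ are measured from $+*$ to $-*$, and their inverses from $-*$ to $+*$.

\medskip\noindent\textbf{Step 1: a closed system.} On the range of $1-P_{j+1}$ we have $S\ge E_{j+1}/\nu\ge E_je^{2K^4}$. Apply Lemma~\ref{le:local} with $E=E_j$, at $\zeta$ and at $\bar\zeta$, and use $M_n(\zeta)^*=M_n(\bar\zeta)$. This gives two facts, for any $\zeta,\zeta'\in\{z,E_0,\dots,E_j\}$.
\begin{itemize}
\item[(i)] $M_n(\zeta)^{-1}-M_n(\zeta')^{-1}$ changes by a negligible amount when it is multiplied by $P_{j+1}$ on both sides.
\item[(ii)] $(1-P_{j+1})M_n(\zeta)^{-1}P_j$ is negligible.
\end{itemize}
By (i) and \eqref{eq:nu},
\begin{equation}\label{eq:sys1}
\nu(\zeta)-\nu=2\alpha^2\big\langle P_{j+1}\fn,\big(M_2(\zeta)^{-1}-M_2(\lambda)^{-1}\big)P_{j+1}\fn\big\rangle+O(\eps)\,.
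\end{equation}
Next write $H_n(\zeta)=H_n(y)+B^*(M_{n+1}(\zeta)^{-1}-M_{n+1}(y)^{-1})B$ with $y=E_{j+1}$. Lemma~\ref{le:decouple} and (i) show that $P_jM_n(\zeta)P_j=(\zeta+G)P_j+\Delta_{n,j}(\zeta)+O(\eps)$, where
\begin{equation}\label{eq:sys2}
\Delta_{n,j}(\zeta)=P_j\Big[\big(\nu(E_{j+1})-\nu\big)S^\parallel+B^*P_{j+2}\big(M_{n+1}(\zeta)^{-1}-M_{n+1}(E_{j+1})^{-1}\big)P_{j+2}B\Big]P_j\,.
\end{equation}
The inverses here have norm at most $1$ from $\|\cdot\|_-$ to $\|\cdot\|_+$. Moreover $\|P_j\fn\|_-^2\lesssim w$, and $\|P_jB\varphi\|_-^2\lesssim w\|\varphi\|_\parallel^2$ by \eqref{eq:basic1}. Hence
\[
|\langle\psi,\Delta_{n,j}\varphi\rangle|\lesssim w\|\psi\|_\parallel\|\varphi\|_\parallel\le\frac w\nu\,\|\psi\|_{+*}\|\varphi\|_{+*}\,,
\]
and $w/\nu\to0$ by \eqref{eq:apriori}. Since $|\zeta+G|\ge(\lambda+G)/\sqrt2$, the operator $\zeta+G+\Delta_{n,j}(\zeta)$ has a uniformly bounded inverse on the range of $P_j$.

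The norm of $H_n$ is $O(\ell)$, so (ii) gives $P_{j+1}M_n(\zeta)P_{j+1}M_n(\zeta)^{-1}P_j=P_j+O(\eps)$. Using (ii) once more,
\begin{equation}\label{eq:sys3}
M_n(\zeta)^{-1}P_j=\big(\zeta+G+\Delta_{n,j+1}(\zeta)\big)^{-1}P_j+O(\eps)\,.
\end{equation}
In particular, $M_n(\zeta)^{-1}P_j$ is uniformly bounded.

\medskip\noindent\textbf{Step 2: iteration.} Apply the change of variables $k\mapsto\lambda^{-1/2}(\sqrt\nu\,k^\parallel,k^\perp)$, implemented unitarily on each level. Let $B_\circ$ and $\fn_\circ$ denote $B$ and $\fn$ for $\alpha=1$ and $\chi\equiv1$. On the ranges of the projections we have $\chi=1+O(\eps)$. So, up to negligible errors and between projections,
\[
G\mapsto\lambda S\,,\qquad\nu S^\parallel\mapsto\lambda S^\parallel\,,\qquad B\mapsto\lambda\sqrt{\pi g}\,B_\circ\,,\qquad\alpha\fn\mapsto\sqrt{\pi g\nu\lambda}\,\fn_\circ\,.
\]
The projection $P_j$ becomes $\mathbf 1_{\{S\le e^{jw}\}}$, and we keep its name. Let $X_{n,j}(\zeta)$ and $Z_{n,j}(\zeta)$ be the images of $\lambda M_n(\zeta)^{-1}P_j$ and $\lambda^{-1}\Delta_{n,j}(\zeta)$. Let $s_j=\nu(E_{j+1})/\nu-1$. Up to negligible errors, \eqref{eq:sys1}--\eqref{eq:sys3} become
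\begin{equation}\label{eq:system}
\begin{aligned}
s_j&=2\pi g\,\big\langle P_{j+2}\fn_\circ,\big(X_{2,j+2}(E_{j+1})-X_{2,j+2}(\lambda)\big)\fn_\circ\big\rangle\,,\\
Z_{n,j}(\zeta)&=P_j\Big[s_jS^\parallel+\pi g\,B_\circ^*P_{j+2}\big(X_{n+1,j+2}(\zeta)-X_{n+1,j+2}(E_{j+1})\big)B_\circ\Big]P_j\,,\\
X_{n,j}(\zeta)&=\big(\zeta/\lambda+S+Z_{n,j+1}(\zeta)\big)^{-1}P_j\,.
\end{aligned}
\end{equation}
The ratio $\zeta/\lambda$ is $e^{\iota\vartheta}$ or a power of $e^w$, and each occurrence of $X$ on the right carries a factor $g$. So \eqref{eq:system} has a unique solution in formal power series in $g$. The coefficients of this solution depend on $w$ and $\vartheta$, but not on $\lambda$, $\alpha$ or $\chi$. In the rescaled norms, $P_jB_\circ$ and $P_j\fn_\circ$ are $O(\sqrt w)$ by \eqref{eq:basic1}. The coefficient of $g^i$ is therefore $O(w^i)$.

We claim that, for every $J$, each $X_{n,j}(\zeta)$ equals the sum of the terms of degree less than $J$ in its series, up to $O((wg)^J)$. For $J=0$ this is the boundedness proved in Step 1. Assume it for $J$. The first two lines of \eqref{eq:system} then determine $s_j$ and $Z_{n,j}$ up to $O((wg)^{J+1})$. A Neumann series in the third line gives the claim for $J+1$.

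\medskip\noindent\textbf{Step 3: the derivative.} Return to the original variables and let $u=R_2(z)\fn$. The resolvent identity and the symmetries stated after \eqref{eq:schur} give
\[
-\nu'(z)=2\alpha^2\sum_{m\ge2}(-1)^m\langle\bar u_m,u_m\rangle\,.
\]
Define $v_2=M_2(z)^{-1}P_1\fn$ and $v_{m+1}=M_{m+1}(z)^{-1}P_1Bv_m$. By Step 2, $\|v_m\|_{+*}^2\lesssim\nu(wg)^{m-1}$ for fixed $m$. Lemma~\ref{le:local} with $E=\lambda$ shows that $\sqrt\lambda\,\|R_m(z)(1-P_1)f\|\le\eps\|f\|_-$ for $f$ in level $m$. Repeated use of \eqref{eq:schur} thus yields
\[
\sqrt\lambda\,\big\|u-v_2-\dots-v_m-R_{m+1}(z)P_1Bv_m\big\|\le\eps\,.
\]
The last term lives above level $m$. By \eqref{eq:energy},
\[
\lambda\|R_{m+1}(z)P_1Bv_m\|^2\le\ell^A\|P_1Bv_m\|_-^2\lesssim\ell^{2A+2}(wg)^m\,,
\]
which is smaller than any prescribed power of $\ell^{-1}$ once $m$ is large. In the rescaled variables, put $Y_2=X_{2,1}(z)\fn_\circ$ and $Y_{m+1}=X_{m+1,1}(z)B_\circ Y_m$. We have shown that, to every order,
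\begin{equation}\label{eq:Y}
-z\nu'(z)\simeq2\nu e^{\iota\vartheta}\sum_{m\ge2}(-1)^m(\pi g)^{m-1}\langle\bar Y_m,Y_m\rangle\,.
\end{equation}
Now insert the series of Step 2. We obtain numbers $b_i(w,\vartheta)=O(w^i)$, independent of $\lambda$, $\alpha$ and $\chi$, such that for every $J$
\begin{equation}\label{eq:floww}
-z\nu'(z)=\nu\sum_{i=1}^Jb_i(w,\vartheta)g^i+O\big(\nu(wg)^{J+1}\big)\,.
\end{equation}
The first of them is
\[
b_1(w,0)=4\pi\int_{|q|^2\le e^w}\frac{\db q}{(1+|q|^2)^2}=1+O(e^{-w})\,.
\]
Taking $J=1$ and $\vartheta=0$ gives $\dd(\nu^{3/2})/\dd\ell\to3\alpha^2/(2\pi)$. Hence $g\sim2/(3\ell)$.

\medskip\noindent\textbf{Step 4: removing the window.} We use that the left-hand side of \eqref{eq:floww} does not depend on $w$. Let $w_j=j^{51}$, with $j$ large, and let $\cos\vartheta\ge2^{-jA}$. For $\ell\in[2^j,2^{j+2}]$, both $w_j$ and $w_{j+1}$ satisfy \eqref{eq:w}. As $\ell$ runs through this interval, $g$ covers an interval $[g_j,2g_j]$ with $g_j\asymp2^{-j}$. On that interval,
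\[
\sum_{i=1}^J\big(b_i(w_j,\vartheta)-b_i(w_{j+1},\vartheta)\big)g^i=O\big((w_jg_j)^{J+1}\big)\,.
\]
All norms on the polynomials of degree at most $J$ are equivalent. So the $i$-th coefficient is $O(w_j^{J+1}2^{-j(J+1-i)})$.

Since $J$ is arbitrary, $b_i(w_j,\vartheta)$ converges to a limit $b_i(\vartheta)$ faster than any power of $2^{-j}$, uniformly for $\cos\vartheta\ge2^{-jA}$. Now use \eqref{eq:floww} with $w=w_j$ for $\ell\in[2^j,2^{j+1}]$, applying the above with $2A$ in place of $A$. This proves \eqref{eq:flow}, with $b_1(0)=1$. The value of $b_2(0)$ is computed in Lemma~\ref{le:twoloop}.
\end{proof}

\section{Proof of the main theorem}\label{se:main}

To invert the Laplace transform we also need a rough bound on a whole vertical line.

\begin{lemma}\label{le:high}
For $\ell$ large and all $z$ with $\Re z=e^{-\ell}$, one has $|\nu(z)|\lesssim\ell$ and $|\nu''(z)|\lesssim\ell^5|z|^{-2}$.
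\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:energy}. By Lemma~\ref{le:resolvent} and Vitali's theorem, it suffices to prove the second for the equation compressed to finitely many levels, uniformly in their number.

Let $\cV=\cN+\ell^2$. By \eqref{eq:basic2}, the norm of $B$ on level $m$, from $\|\cdot\|_+$ to $\|\cdot\|_-$, is $O(\sqrt{m(\ell+\log m)})$. As $\ell\to\infty$ this is $o(m+\ell^2)$, uniformly in $m$. For fixed $a$, conjugation by $\cV^a$ therefore changes $B-B^*$ by an operator of norm at most $\frac12$. Let $u=R_2(z)f$, and test its equation against $\cV^{2a}u$. Taking the real part and then the modulus, we get
\[
\|\cV^au\|_+^2\le2|\langle\cV^au,\cV^af\rangle|\,,\qquad|z|\,\|\cV^au\|^2\lesssim\|\cV^{a+1/2}u\|_+^2+|\langle\cV^au,\cV^af\rangle|\,.
\]
For $f=\fn$ these give $|z|\,\|\cV^aR_2\fn\|^2\lesssim\|\cV^{a+1/2}\fn\|_-^2\lesssim\ell^{4a+3}$. For general $f$ they give $|z|\,\|R_2f\|\lesssim\|\cV f\|$. Hence
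\[
|\nu''(z)|=4\alpha^2|\langle R_2^*\fn,R_2^2\fn\rangle|\lesssim|z|^{-1}\|R_2\fn\|\,\|\cV R_2\fn\|\lesssim\ell^5|z|^{-2}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\textbf{Step 1: the real axis.} Let $X(\ell)=2/(3g)=\frac{2\pi}{3\alpha^2}\nu(e^{-\ell})^{3/2}$. By Theorem~\ref{th:flow}, $X\sim\ell$ and
\[
\frac{\dd X}{\dd\ell}\simeq\sum_{i\ge1}b_i(0)\Big(\frac2{3X}\Big)^{i-1}=1+\frac\kappa X+\cdots\,,
\]
because $\frac23b_2(0)=\kappa$. Take the reciprocal and integrate in $X$. This gives universal numbers $c_j$ and a constant of integration $\gamma$ such that
\[
\ell+\gamma\simeq X-\kappa\log X-\sum_{j\ge1}c_jX^{-j}\,.
\]
With $s=\ell+\gamma$, successive substitution inverts this relation:
\[
X\simeq s+\kappa\log s+\sum_{j\geq1}p_j(\log s)s^{-j}\,,\qquad p_1(u)=\kappa^2u+c_1\,.
\]
Together with Proposition~\ref{pr:limit}, this proves \eqref{eq:main1}. The function $\nu$ depends on $\fw$ only through $\alpha$, and hence so does $\gamma$.

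\medskip\noindent\textbf{Step 2: complex Laplace variable.} Let $\Phi_J$ be the function obtained from \eqref{eq:Phi} by keeping the terms with $j\le J$. Let $F(\varsigma)=-e^{-\varsigma}\nu'(e^{-\varsigma})$, which is analytic in the strip $|\operatorname{Im}\varsigma|<\frac\pi2$. The series $\Phi$ solves the flow equation formally, so $F(\ell)-\Phi_J'(\ell)=O(\ell^{-J})$ on the real axis. On closed substrips this difference is $O(\ell)$, by \eqref{eq:energy}.

Fix $\vartheta$. The two-constants theorem, applied in a rectangle with base $[\ell-1,\ell+1]$, gives $(F-\Phi'_J)(\ell-\iota\vartheta)=O(\ell^{1-cJ})$ with $c=c(\vartheta)>0$. Since $J$ is arbitrary, $F(\ell-\iota\vartheta)\simeq\Phi'(\ell-\iota\vartheta)$.

On the other hand, by the flow equation each derivative $\Phi^{(j)}(\ell)$ is $\nu$ times a power series in $g$ of order at least $j$. Taylor's formula then provides polynomials $\tilde b_i$ such that, uniformly in $|\vartheta|\le\frac\pi2$,
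\[
\Phi_J'(\ell-\iota\vartheta)=\nu(e^{-\ell})\sum_{i\le J}\tilde b_i(\vartheta)g^i+O(\ell^{-J})\,.
\]
Comparing with \eqref{eq:flow} for fixed $\vartheta$ shows that $\tilde b_i=b_i$. Now \eqref{eq:flow}, and its integral in $\vartheta$, give
\begin{equation}\label{eq:complex}
-z\nu'(z)=\Phi_J'\big(\log\tfrac1z\big)+O(\ell^{-J})\,,\qquad\nu(z)=\Phi_J\big(\log\tfrac1z\big)+O(\ell^{-J})\,,
\end{equation}
uniformly for $|z|=e^{-\ell}$ and $\Re z\ge\ell^{-A}|z|$, for every fixed $A$.

\medskip\noindent\textbf{Step 3: inversion.} Let $\ell=\log t$, $z=t^{-1}+\iota\omega$ and $\omega_0=\ell^A/t$, where $A=J+6$. Define
\begin{align*}
\mathcal E_2(z)&=\frac1{z^2}\Big(\nu(z)-\sum_{j\le J}\Phi_J^{(j)}(\ell)\frac{(-\log zt)^j}{j!}\Big)\,,\\
\mathcal E_1(z)&=\frac1z\Big(-z\nu'(z)-\sum_{j\le J}\Phi_J^{(j+1)}(\ell)\frac{(-\log zt)^j}{j!}\Big)\,.
\end{align*}
For $|\omega|\le\omega_0$, \eqref{eq:complex} (with $A+1$) and Taylor's formula give $|\mathcal E_a(z)|\lesssim\ell^{-J}|z|^{-a}$, for $a=1,2$. For all $\omega$, Lemma~\ref{le:high} gives $|\mathcal E_2(z)|+|\mathcal E_1'(z)|\lesssim\ell^5(1+\log|zt|)^J|z|^{-2}$.

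By Proposition~\ref{pr:limit}, $\nu(z)/z^2$ and $-\nu'(z)$ are the Laplace transforms of $r\mapsto r(2D(r)-1)$ and $r\mapsto2\alpha^2r\,\sC(r)$. Also, $z^{-a}(zt)^{-\delta}$ is the transform of $r\mapsto r^{a-1}(r/t)^\delta/\Gamma(a+\delta)$. Expand this identity in powers of $\delta$. It follows that $\mathcal E_a$ is the transform of a continuous function $h_a$ on $(0,\infty)$, and that $h_2(t)/t$ and $h_1(t)$ are the errors in the truncated forms of \eqref{eq:main2} and \eqref{eq:main3}.

Fourier inversion gives
\[
h_2(t)=\frac1{2\pi}\int_\R e^{zt}\mathcal E_2(z)\,\dd\omega\,,\qquad t\,h_1(t)=-\frac1{2\pi}\int_\R e^{zt}\mathcal E_1'(z)\,\dd\omega\,,
\]
and both integrals converge absolutely. In each of them the region $|\omega|>\omega_0$ contributes $O(t\ell^{-J})$. The rest of the first integral is $O(t\ell^{-J})$. After one integration by parts, the rest of the second is
\[
O\Big(\frac{\ell^{-J}}{\omega_0}+t\ell^{-J}\int_{-\omega_0}^{\omega_0}\frac{\dd\omega}{|z|}\Big)=O(t\ell^{-J}\log\ell)\,.
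\]
Since $J$ is arbitrary, \eqref{eq:main2} and \eqref{eq:main3} follow.
\end{proof}

\appendix

\section{Replacement Lemma}\label{ap:repl}

In Lemma~\ref{le:decouple} we replaced a small total momentum by zero. We justify this here, using only the results of Sections~\ref{se:prelim} and~\ref{se:trunc}.

\begin{lemma}\label{le:boost}
If $y$ is real and admissible and $|p|^2\le ye^{-K^2}$, then $|\sigma_p(y)-\sigma_0(y)|\le\eps$.
\end{lemma}

\begin{proof}
The norms $\|\cdot\|_\pm$ are taken with $x=y$. By Proposition~\ref{pr:trunc}, we may replace $\cL_2$ by its compression to the levels $2,\dots,K$. We work with this compression throughout, and we set $\delta=e^{-K}$.

\medskip\noindent\textbf{Step 1: smoothing the cut-off.} This step is needed only for the sharp cut-off. Let $\chi_\delta(k)=\theta((|k|-1)/\delta)$, where $\theta$ is a fixed smooth function decreasing from $1$ to $0$ on $[-1,1]$. Thus $\chi_\delta=\chi$ outside the shell $\{||k|-1|\le\delta\}$. Let $Q$ be the indicator of the configurations in which some subset of the particles has its total momentum in the shell, and let $Q^c=1-Q$.

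A splitting preserves all existing subset sums, so $Q^cBQ=0$. If a splitting leads from $Q^c$ to $Q$, the relevant subset contains exactly one child. Then $q$ lies in a set of area $O(2^K\delta)$, and $S(k')\gtrsim1/K$. By \eqref{eq:basic1}, for either cut-off,
\[
\|QBQ^c\varphi\|_-^2\lesssim K^32^K\delta\,\|\varphi\|_+^2\,,\qquad\|Q\fn_p\|_-^2\lesssim\delta\,.
\]
Let $u=Q^cu$ solve $Q^c(y-\cL)Q^cu=Q^c\fn_p$. This equation is the same for $\chi$ and for $\chi_\delta$. For either cut-off, $(y-\cL)u-\fn_p=-QBQ^cu-Q\fn_p$ is negligible in $\|\cdot\|_-$. The two values of $\sigma_p(y)$ therefore differ by $O(\eps)$, and likewise at $p=0$.

We may now assume that the inverse Fourier transform $\rho$ of the cut-off satisfies
\begin{equation}\label{eq:rho}
|\rho(h)|+|\nabla\rho(h)|\lesssim\delta^{-4}(1+|h|)^{-4}\,.
\end{equation}

\medskip\noindent\textbf{Step 2: a change of gauge.} In position space, $\sH_m^p$ consists of the symmetric functions of $\sx_1,\dots,\sx_m$ that are multiplied by $e^{\iota p\cdot a}$ when all the points are translated by $a$. Their $L^2$ norm is taken modulo translations, and $S=-\frac12\Delta$. Define
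\[
\mathsf c(\sx_{1:m})=\big(\min_i\sx_i^\parallel,\ \min_i\sx_i^\perp\big)\,,\qquad U\varphi=e^{\iota p\cdot\mathsf c}\varphi\,.
\]
Then $U$ is unitary from $\sH_m^0$ to $\sH_m^p$. Since $|\nabla(p\cdot\mathsf c)|\le|p|$ almost everywhere,
\begin{equation}\label{eq:gaugeS}
|\langle U\psi,SU\varphi\rangle-\langle\psi,S\varphi\rangle|\lesssim|p|\,y^{-1/2}\,\|\psi\|_+\|\varphi\|_+\,.
\end{equation}
By \eqref{eq:B}, $\langle\psi,B\varphi\rangle=\alpha m(m+1)!\,\langle\mathsf T\psi,\mathsf D\varphi\rangle_{L^2}$, where
\begin{align*}
\mathsf T\psi(\sx_{1:m})&=\iint\rho(h)\rho(h')\,\psi(\sx_1-h,\sx_1-h',\sx_{2:m})\,\dd h\,\dd h'\,,\\
\mathsf D\varphi(\sx_{1:m})&=-\iota\int\partial^\parallel\rho(h)\,\varphi(\sx_1-h,\sx_{2:m})\,\dd h\,.
\end{align*}
In Fourier variables one sees that $(m+1)!\,\|\mathsf T\psi\|_{L^2}^2\lesssim\ell\|\psi\|_+^2$ and $m!\,\|\mathsf D\varphi\|_{L^2}^2\lesssim\|\varphi\|_+^2$.

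The function $\mathsf c$ does not change when a point is duplicated. Hence
\[
|\mathsf c(\sx_1-h,\sx_1-h',\sx_{2:m})-\mathsf c(\sx_{1:m})|\lesssim|h|+|h'|\,.
\]
Let $\tilde\rho(h)=(1+|h|)|\rho(h)|$. Minkowski's inequality in $h$, Cauchy--Schwarz in $h'$ and \eqref{eq:rho} give
\[
\|\mathsf TU\psi-U\mathsf T\psi\|_{L^2}\lesssim|p|\,\|\tilde\rho\|_{L^1}\|\tilde\rho\|_{L^2}\|\psi\|_{L^2}\lesssim|p|\,\delta^{-8}\|\psi\|_{L^2}\,.
\]
Similarly, $\|\mathsf DU\varphi-U\mathsf D\varphi\|_{L^2}\lesssim|p|\,\delta^{-4}\|\varphi\|_{L^2}$.

Now $\|\cdot\|\le y^{-1/2}\|\cdot\|_+$, and $|p|y^{-1/2}\delta^{-8}\le e^{8K-K^2/2}$ is negligible. Together with \eqref{eq:gaugeS}, this shows that the forms $U^*(y-\cL)U$ and $y-\cL$ in total momentum zero differ by at most $\eps\|\psi\|_+\|\varphi\|_+$. On level $2$ we have $\langle\fn_p,\psi\rangle=2\,\mathsf T\psi(0)$, so also $\|U^*\fn_p-\fn_0\|_-\le\eps$. The real parts of both forms are at least $\frac12\|\cdot\|_+^2$. The resolvent identity now gives the claim.
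\end{proof}

\section{The Two-Loop Coefficient}\label{ap:twoloop}

\begin{lemma}\label{le:twoloop}
The coefficient $b_2(w,0)$ in \eqref{eq:floww} converges to $\frac12(1+3\log\frac43)$ as $w\to\infty$.
\end{lemma}

\begin{proof}
We use the rescaled variables of \eqref{eq:system}, with $\vartheta=0$. A vector in level $2$ is an even function $h(a)$ of the configuration $(a,-a)$. On this level $S=|a|^2$ and $S^\parallel=(a^\parallel)^2$. On level $3$ the configurations are $(a,b,-a-b)$, and $S=|a|^2+|b|^2+a\cdot b$.

By \eqref{eq:B}, $B_\circ h=-\frac23\sum_{i=1}^3k_i^\parallel h(k_i)$. So for real $h,h'$ and a symmetric function $V$ on level $3$, we have $\langle h,h'\rangle=2\int hh'\,\db a$ and
\begin{equation}\label{eq:three}
\langle B_\circ h,VB_\circ h'\rangle=8\iint\big[(a^\parallel)^2h(a)h'(a)+2a^\parallel b^\parallel h(a)h'(b)\big]V\,\db a\,\db b\,.
\end{equation}
Let $f(a)=(1+|a|^2)^{-1}$ and $y=e^{3w}$, and let $V_\zeta=(\zeta+S)^{-1}$ on level $3$. By \eqref{eq:system}, the coefficient of $g$ in $Z_{2,2}(\lambda)$ is
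\[
Z=P_2\big[(-\log y+O(e^{-w}))S^\parallel+\pi B_\circ^*P_4(V_1-V_y)B_\circ\big]P_2\,.
\]
By \eqref{eq:Y},
\[
b_2(w,0)=-4\pi\langle P_1f^2,ZP_1f\rangle-2\pi^2\langle B_\circ P_1f,P_1V_1^2B_\circ P_1f\rangle\,.
\]
On level $3$ we can write $S=|b+\frac a2|^2+\frac34|a|^2$. Hence, for $|a|^2\le e^w$,
\[
4\pi\int P_4(V_1-V_y)\,\db b=\log y-\log\big(1+\tfrac34|a|^2\big)+O(e^{-w})\,.
\]
The terms $\log y$ cancel in $Z$. Let $h,h'$ lie in the range of $P_1$. Since $V_y\le1/y$, the contribution of $V_y$ to the second term of \eqref{eq:three} is $O(e^{-w})\|h\|_\parallel\|h'\|_\parallel$. Up to an error of this size, therefore,
\[
\langle h,Zh'\rangle=-2\int(a^\parallel)^2hh'\log\big(1+\tfrac34|a|^2\big)\db a+16\pi\iint a^\parallel b^\parallel h(a)h'(b)V_1\,\db a\,\db b\,.
\]
We have $\|P_1f\|_\parallel^2\lesssim w$, and all the remaining integrals converge absolutely without the projections. So we may let $w\to\infty$. By rotation invariance we may replace $(a^\parallel)^2$ by $\frac12|a|^2$ and $a^\parallel b^\parallel$ by $\frac12a\cdot b$. Using also $4\pi\int V_1^2\,\db b=(1+\frac34|a|^2)^{-1}$, the limit is $I_1+I_2$, where
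\begin{align*}
I_1&=\int_0^\infty\Big[\frac{s\log(1+\frac34s)}{(1+s)^3}-\frac{s}{2(1+s)^2(1+\frac34s)}\Big]\dd s\,,\\
I_2&=-16\pi^2\iint a\cdot b\,\big[2f(a)^2f(b)V_1+f(a)f(b)V_1^2\big]\db a\,\db b\,.
\end{align*}
Integrating the logarithm by parts gives
\[
I_1=\frac12\int_0^\infty\frac{3+2s}{(1+s)^2(4+3s)}\,\dd s=\frac12\Big(1-\log\frac43\Big)\,.
\]
For $I_2$, let $F_\zeta(a,b)=a\cdot b\,(\zeta+|a|^2)^{-1}(\zeta+|b|^2)^{-1}V_\zeta$. Then $I_2=16\pi^2\iint\partial_\zeta F_\zeta|_{\zeta=1}\,\db a\,\db b$, and $F_\zeta(ra,rb)=r^{-4}F_{\zeta/r^2}(a,b)$. After rescaling $b$ by $|a|$, the integral over $|a|$ becomes the integral of $\partial_\zeta F_\zeta$ over $\zeta\in(0,\infty)$. With $e$ a unit vector, this gives
\begin{align*}
I_2=-4\pi\int F_0(e,b)\,\db b&=-\frac1\pi\int_0^\infty\!\!\int_0^{2\pi}\frac{\cos\theta\,\dd\theta\,\dd r}{1+r^2+r\cos\theta}
=2\int_0^\infty\Big(\frac{1+r^2}{\sqrt{1+r^2+r^4}}-1\Big)\frac{\dd r}r\\
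&=2\int_\R\Big(\frac{2\cosh u}{\sqrt{4\sinh^2u+3}}-1\Big)\dd u=2\log\frac43\,.
\end{align*}
Thus $I_1+I_2=\frac12(1+3\log\frac43)$.
\end{proof}

\end{document}
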